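\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}

\newtheorem{MainTheorem}{Theorem}
\newtheorem{MainCorollary}{Corollary}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Proposition]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\Length}{Length}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\pv}{p.v.}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\epsilon}

\title[A projective isoperimetric inequality]{A projective isoperimetric inequality in Funk geometry and the Weil--Petersson class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp inequality for planar convex bodies which is invariant under projective maps and projective duality. In the Funk geometry of a smooth convex body, the perimeter of a large ball minus its Holmes--Thompson area has a limit. We show that the limit is at most $2\pi$, with equality only for ellipses. Up to a constant factor, it is the regularized volume that Faifman introduced as a projective analogue of the M\"obius energy of knots.

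The deficit is an explicit integral of triple ratios of boundary flags. We use it to extend the regularized volume to all planar convex bodies, and prove that the extension is finite precisely when the boundary is of Weil--Petersson class. We also construct the regularized volume in every even dimension, and prove the corresponding sharp inequality in dimension three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Volume growth in Funk geometry}
Let $K\subset\R^n$ be a convex body. The Funk metric on $\inter(K)$ is the Finsler metric whose unit ball at $x$ is $K-x$. Its outward ball of radius $R$ around $c$ is $B_R=c+(1-e^{-R})(K-c)$, and its symmetrization is the Hilbert metric. Faifman \cite{Fai} observed that its Holmes--Thompson volume $\vol_K$ is projectively invariant, although the metric is not.

The volume of balls is tied to the classical affine inequalities. Small balls see the volume product. If $K$ is smooth, the leading term of $\vol_K(B_R)$ as $R\to\infty$ is given by the centro-affine surface area \cite{BBV,Fai}. If $K$ is a polytope, the leading term counts flags \cite{FVW}; see \cite{Win} for a direct relation between the number of flags and the volume product. Neither the volume product nor the centro-affine area is a projective invariant, and the inequalities that they satisfy require a choice of center.

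In search of an invariant of the body alone, Faifman considered, following Brylinski \cite{Bry}, the Beta function
\[
B_K(z)=\int_{K\times K^\vee}\langle x,\xi\rangle^z\,dx\,d\xi .
\]
Here $K$ and its dual $K^\vee$ are viewed as subsets of the sphere $S^n$. For $n=2$ he proved that the analytic continuation of $B_K$ to $z=-3$ is a projective invariant. He compared it with O'Hara's M\"obius energy \cite{OH}, and left open both its meaning in terms of the Funk metric and its extension to higher dimensions.

The theory of the M\"obius energy has two basic theorems. The round circle is the unique minimizer, by Freedman, He and Wang \cite{FHW}. The curves of finite energy form a critical Sobolev class, by Blatt \cite{Bla}, and Bishop \cite{Bis} showed that in the plane they are the Weil--Petersson curves. We prove the projective counterparts of both theorems.

\subsection{Summary of results}
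A convex body is called \emph{smooth} if its boundary is $C^\infty$ with positive Gaussian curvature. We write $\omega_n$ for the volume of the Euclidean unit ball. The first result identifies the invariant.

\begin{MainTheorem}\label{main:regularized}
Let $n$ be even and $K\subset\R^n$ a smooth convex body. As $R\to\infty$,
\[
\vol_K(B_R)=\sum_{j=0}^{n/2-1}c_j\,e^{(\frac{n-1}{2}-j)R}+\V(K)+o(1).
\]
The constant term $\V(K)$ does not depend on the center of the balls. It is a projective invariant, $\V(K)=\V(K^\vee)$, and $B_K(-n-1)=\omega_n\V(K)$ in the sense of analytic continuation.
\end{MainTheorem}

Now let $n=2$ and $o\in\partial K$. Choose an affine chart in which the tangent line at $o$ is at infinity, and $o$ is the vertical direction. Then $K$ becomes the epigraph of a convex function $\varphi:\R\to\R$. Put
\begin{equation}\label{eq:F}
F(s,t)=\varphi(t)-\varphi(s)-\varphi'(s)(t-s),\qquad q(s,t)=\frac{F(t,s)}{F(s,t)}.
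\end{equation}
The number $q$ is the triple ratio of the tangent flags at $o$ and at the two boundary points over $s$ and $t$. Define
\begin{equation}\label{eq:energy}
\E_o(K)=\E(\varphi)=\iint_{s<t}\Bigl(q+\frac1q-2\Bigr)\frac{ds\,dt}{(t-s)^2}\ \geq 0 .
\end{equation}
Our main result is the following. Here $\Length_K$ is the Hilbert length, which is also the one-dimensional Holmes--Thompson volume of the Funk metric.

\begin{MainTheorem}\label{main:inequality}
For every smooth planar convex body $K$ and every $o\in\partial K$,
\begin{equation}\label{eq:main}
\V(K)=\lim_{R\to\infty}\bigl(\vol_K(B_R)-\Length_K(\partial B_R)\bigr)=-2\pi+\frac1{2\pi}\E_o(K).
\end{equation}
In particular $\V(K)\geq-2\pi$, with equality if and only if $K$ is an ellipse.
\end{MainTheorem}

Thus ellipses, which maximize the leading term of the volume growth about the centroid, minimize the constant term. No symmetry or centering is assumed.

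To treat arbitrary planar convex bodies, we pass to the lower semicontinuous envelope in the Hausdorff topology,
\[
\overline\V(K)=\inf\bigl\{\liminf_{j\to\infty}\V(K_j):\ K_j\text{ smooth},\ K_j\to K\bigr\}.
\]
Call $K$ \emph{regular} if it is strictly convex with $C^1$ boundary. Then $\varphi$ and $\E_o(K)$ are still defined, and $\varphi'$ is a homeomorphism of $\R$. An increasing homeomorphism $h$ of $\R$ is of \emph{Weil--Petersson class} if it is locally absolutely continuous and
\[
\iint_{\R^2}\frac{|\log h'(s)-\log h'(t)|^2}{(s-t)^2}\,ds\,dt<\infty .
\]
This class comes from universal Teichm\"uller theory \cite{TT}, and the description above is due to Shen and Shen--Tang \cite{She,ST}.

\begin{MainTheorem}\label{main:WP}
For a planar convex body $K$, the following are equivalent.
\begin{enumerate}
\item $\overline\V(K)<\infty$.
\item $K$ is regular, and $\E_o(K)<\infty$ for some $o\in\partial K$.
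\item $K$ is regular, and $\varphi'$ is of Weil--Petersson class for some $o\in\partial K$.
\end{enumerate}
In that case, {\rm(2)} and {\rm(3)} hold for every $o$, and $\overline\V(K)=-2\pi+\frac1{2\pi}\E_o(K)$. Hence $\overline\V$ extends $\V$, and ellipses are its only minimizers.
\end{MainTheorem}

\begin{MainCorollary}\label{cor:hyperbolic}
If $\overline\V(K)\leq M$, then the Hilbert metric of $K$ is Gromov hyperbolic, with a constant depending only on $M$.
\end{MainCorollary}

In dimension three, the role of $\V$ is played by the coefficient of $R$. Let $dA$ be the centro-affine area element of $\partial K$ with respect to the center of the balls, and $\Omega(K)=\int dA$. Let $C_0$ be the Fubini--Pick cubic form, normalized as in section \ref{sec:three}.

\begin{MainTheorem}\label{main:three}
For a smooth convex body $K\subset\R^3$,
\[
\vol_K(B_R)=\frac{\Omega(K)}4e^R+\Bigl(-\pi+\frac1{48}\int_{\partial K}|C_0|^2dA\Bigr)R+O(1).
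\]
The coefficient of $R$ is at least $-\pi$, with equality only for ellipsoids.
\end{MainTheorem}

We do not prove an inequality for $n\geq4$.

Several of the ideas have precedents. Theorem \ref{main:regularized} follows the pattern of volume renormalization in conformal geometry \cite{Gra}, which Marugame \cite{Mar} carried out for the Blaschke metric of a convex domain. The boundary expansion of the Funk volume density, and the appearance in it of the Fubini--Pick invariant, go back to Sasaki \cite{Sas}. Sending a point of the curve to infinity is the device of \cite{FHW}, and \eqref{eq:main} plays the role of the Doyle--Schramm cosine formula, see \cite{KS}. Lemma \ref{lem:liouville} is the transformation law of a Lorentzian Liouville action; such actions were attached to positive curves by Labourie, Toulisse and Wang \cite{LTW}. The link between quasisymmetry and the hyperbolicity of Hilbert metrics is due to Benoist \cite{Ben}.

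\subsection{Plan of the paper}
Section \ref{sec:prelim} fixes notation, and Theorem \ref{main:regularized} is proved in section \ref{sec:regularized}. In section \ref{sec:inequality} we express $\V$ through an indefinite quadratic integral on $\partial K\times\partial K$. A wave equation satisfied by $F$ turns this expression into the positive integral \eqref{eq:energy}, proving Theorem \ref{main:inequality}. Theorem \ref{main:WP} and Corollary \ref{cor:hyperbolic} are proved in section \ref{sec:WP}, and Theorem \ref{main:three} in section \ref{sec:three}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Funk geometry}
Convex bodies have non-empty interior. We write $K^o$ for the polar body, and $K^x=(K-x)^o$. For $D\subset\inter(K)$,
\[
\vol_K(D)=\frac1{\omega_n}\int_D|K^x|\,dx .
\]
If $0\in\inter(K)$, then $K^x$ is the image of $K^o$ under $\xi\mapsto\xi/(1-\langle\xi,x\rangle)$, so that
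\begin{equation}\label{eq:polar}
|K^x|=\int_{K^o}(1-\langle\xi,x\rangle)^{-n-1}d\xi .
\end{equation}
We use two facts from \cite[Section 3]{Fai}. The measure $\vol_K$ is projectively invariant. If $K$ is centrally projected to $S^n$, and $K^\vee=\{\xi\in S^n:\langle x,\xi\rangle\geq0\ \forall x\in K\}$, then
\begin{equation}\label{eq:spherical}
\vol_K(D)=\frac1{\omega_n}\int_{D\times K^\vee}\langle x,\xi\rangle^{-n-1}dx\,d\xi .
\end{equation}
For balls centered at the origin we write
\[
B_R=\rho K,\qquad \rho=1-e^{-R}=\frac1{1+\eps}.
\]

\subsection{Convex curves seen from a boundary point}
We use homogeneous coordinates $[1:t:y]$ on $\R\PP^2$, with $o=[0:0:1]$. The regular bodies tangent at $o$ to the line at infinity are, up to reflection, the closures of the epigraphs of those $C^1$ functions $\varphi$ for which $\varphi'$ is an increasing homeomorphism of $\R$. Such $\varphi$ will also be called regular. For regular functions, locally uniform convergence is equivalent to Hausdorff convergence of the bodies, and implies pointwise convergence of the derivatives.

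Let $\mu=d\varphi'$, a positive measure. For $s<t$,
\begin{equation}\label{eq:moments}
F(s,t)=\int_s^t(t-x)\,d\mu(x),\qquad F(t,s)=\int_s^t(x-s)\,d\mu(x).
\end{equation}
Thus $\E(\varphi)$ is unchanged if $\mu$ is multiplied by a positive constant, or moved by an affine map of $\R$. For $s\neq t$ put
\[
u(s,t)=\log\frac{2F(s,t)}{(t-s)^2}.
\]
Since $F(s,t)+F(t,s)=(t-s)(\varphi'(t)-\varphi'(s))=(t-s)F_t(s,t)$, we have
\begin{equation}\label{eq:ut}
\partial_t\log F=\frac{1+q}{t-s},\qquad u_t=\frac{q-1}{t-s},\qquad u(t,s)-u(s,t)=\log q .
\end{equation}

\begin{Lemma}\label{lem:equality}
For regular $K$, one has $\E_o(K)=0$ if and only if $K$ is an ellipse.
\end{Lemma}
\begin{proof}
If $\E_o(K)=0$, then $q=1$ and $u_t=0$. So $\varphi$ is quadratic on every half-line $(s,\infty)$, and hence on $\R$. The converse is clear from \eqref{eq:moments}.
\end{proof}

\subsection{The space $H^{1/2}$}
For a measurable $\sigma:\R\to\R$ set
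\[
\|\sigma\|^2=\iint_{s<t}\frac{|\sigma(s)-\sigma(t)|^2}{(t-s)^2}\,ds\,dt .
\]
Assume $\|\sigma\|<\infty$. Let $\sigma_I$ be the mean of $\sigma$ on an interval $I$, and $\osc(\sigma,I)^2$ the mean of $|\sigma-\sigma_I|^2$. Fubini's theorem gives
\begin{equation}\label{eq:osc}
\iint_{s<t}\osc(\sigma,[s,t])^2\frac{ds\,dt}{(t-s)^2}=\frac16\|\sigma\|^2 .
\end{equation}
We need two standard facts. First, $\sigma$ can be approximated in the seminorm $\|\cdot\|$ by functions in $C_c^\infty(\R)$. Second, the Lebedev--Milin (or Trudinger) inequality states that if $\|\sigma\|\leq M$, then
\begin{equation}\label{eq:trudinger}
\frac1{|I|}\int_Ie^{4|\sigma-\sigma_I|}\leq C(M)\qquad\text{for every interval }I.
\end{equation}

\section{The regularized volume in even dimensions}\label{sec:regularized}

A \emph{defining function} of $K$ is a continuous function $\delta$, positive in $\inter(K)$ and smooth near $\partial K$, with $\delta=0$ and $d\delta\neq0$ on $\partial K$. The Funk balls are the sets $\{\delta\geq e^{-R}\}$, where $1-\delta$ is the Minkowski functional of $K$ with respect to their center.

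\begin{proof}[Proof of Theorem \ref{main:regularized}]
We work on $S^n$, and put $I_z(x)=\int_{K^\vee}\langle x,\xi\rangle^zd\xi$. For $x$ near $\partial K$, the function $\xi\mapsto\langle x,\xi\rangle$ has a unique minimum on $K^\vee$. It lies on $\partial K^\vee$, is non-degenerate along $\partial K^\vee$, and the normal derivative there is non-zero. The minimal value $\delta_0(x)$ is a defining function near $\partial K$.

By the Morse lemma with parameters, there are local coordinates $(y,y_n)\in\R^{n-1}\times\R_+$ on $K^\vee$ in which $\langle x,\xi\rangle=\delta_0(x)+|y|^2+y_n$. Rescaling $y$ by $\sqrt w$ and $y_n$ by $w$, we see that the volume of $\{|y|^2+y_n\leq w\}$ is $w^{(n+1)/2}$ times an even smooth function of $\sqrt w$, that is, a smooth function of $w$. Therefore, for some $w_0>0$ and a smooth function $a$,
\[
I_z(x)=\int_0^{w_0}(\delta_0+w)^zw^{\frac{n-1}2}a(x,w)\,dw+\dots,
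\]
where the omitted term is bounded in $x$ and entire in $z$.

Expand $a$ in powers of $w$, with remainder $O(w^{n+2})$. For $\mathrm{Re}\,z>-n-2$, the remainder contributes a bounded term. For $\alpha>0$ and $\delta_0<w_0$,
\[
\int_0^{w_0}(\delta_0+w)^zw^{\alpha-1}dw=\frac{\Gamma(\alpha)\Gamma(-z-\alpha)}{\Gamma(-z)}\,\delta_0^{z+\alpha}+\sum_{k\geq0}\binom zk\frac{w_0^{z+\alpha-k}}{z+\alpha-k}\,\delta_0^k .
\]
This follows for $\mathrm{Re}\,z<-\alpha$ by writing $\int_0^{w_0}=\int_0^\infty-\int_{w_0}^\infty$, and then by analytic continuation. As $n$ is even, the values of $\alpha$ that occur lie in $\frac12+\mathbb Z$.

Let $Z=\{\mathrm{Re}\,z>-n-2\}\setminus(\frac12+\mathbb Z)$, a connected open set. Let $\delta$ be any defining function, so that $\delta/\delta_0$ is smooth and positive near $\partial K$. We have shown that near $\partial K$,
\[
I_z=\delta^{\,z+\frac{n+1}2}A_z+E_z .
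\]
Here $A_z$ is smooth up to the boundary and $E_z$ is bounded, and both depend holomorphically on $z\in Z$. Integrate the first term over the level sets of $\delta$, and apply Taylor's formula once more. We find that as $r\to0$,
\begin{equation}\label{eq:expansion}
\int_{\{\delta\geq r\}}I_z(x)\,dx=C(z)+\sum_{j=0}^{n}c_j(z)\,r^{z+\frac{n+3}2+j}+o(1),
\end{equation}
with $C$ holomorphic on $Z$.

For $\mathrm{Re}\,z>0$ we may let $r\to0$, and obtain $C(z)=B_K(z)$. So $C$ is the analytic continuation of $B_K$, and does not depend on $\delta$. At $z=-n-1$, the left hand side of \eqref{eq:expansion} is $\omega_n\vol_K\{\delta\geq r\}$ by \eqref{eq:spherical}, and none of the exponents $j-\frac{n-1}2$ vanishes. This proves the expansion, with the constant term $B_K(-n-1)/\omega_n$ for every defining function.

Projective maps preserve the Funk volume, and take defining functions to defining functions. Hence $\V$ is a projective invariant. Finally, $B_K=B_{K^\vee}$.
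\end{proof}

\section{The projective isoperimetric inequality}\label{sec:inequality}

\subsection{An integral over the boundary}
Let $K\subset\R^2$ be smooth, with $0\in\inter(K)$. Parametrize $\partial K$ counterclockwise by $x(t)$, and let $\xi(t)\in\partial K^o$ satisfy $\langle\xi(t),x(t)\rangle=1$. Put
\[
G(s,t)=1-\langle\xi(s),x(t)\rangle,\qquad g(t)=\langle\xi'(t),x'(t)\rangle>0,\qquad \Omega=\oint\sqrt g\,dt .
\]
The function $G$ is \emph{admissible}: it is smooth on the torus, positive off the diagonal, and vanishes on the diagonal to order exactly two. Indeed $G=\frac12g(s)(t-s)^2+O(|t-s|^3)$. For any admissible function define
\[
W_\eps(G)=-\iint\partial_s\log(G+\eps)\,\partial_t\log(G+\eps)\,ds\,dt .
\]
This does not depend on the parametrization of the circle.

\begin{Lemma}\label{lem:stokes}
It holds that $2\pi\vol_K(\rho K)=W_\eps(G)$. As $\eps\to0$,
\[
\vol_K(\rho K)\sim\frac{\Omega}{\sqrt{2\eps}},\qquad \Length_K(\partial(\rho K))=\frac{\Omega}{\sqrt{2\eps}}+O(\sqrt\eps).
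\]
\end{Lemma}
\begin{proof}
We have
\[
|K^z|=\frac12\oint\frac{\det(\xi,\xi')\,ds}{(1-\langle\xi,z\rangle)^2},\qquad
d_z\frac{\langle\xi',dz\rangle}{1-\langle\xi,z\rangle}=\frac{\det(\xi,\xi')\,dz_1\wedge dz_2}{(1-\langle\xi,z\rangle)^2}.
\]
By the Stokes theorem,
\[
2\pi\vol_K(\rho K)=\iint\frac{\rho\langle\xi'(s),x'(t)\rangle}{1-\rho\langle\xi(s),x(t)\rangle}\,ds\,dt=-\iint\frac{G_{st}}{G+\eps}\,ds\,dt .
\]
The last integral equals $W_\eps(G)$, since $\partial_s\partial_t\log(G+\eps)$ has integral zero. Substituting $t=s+\sqrt\eps\,\tau$, we see that it is asymptotic to
\[
\frac1{\sqrt\eps}\oint ds\int_\R\frac{g\,d\tau}{1+g\tau^2/2}=\frac{2\pi\Omega}{\sqrt{2\eps}} .
\]

The tangent line $\tau\mapsto\rho(x+\tau x')$ meets $\partial K$ where $\|x+\tau x'\|_K=1+\eps$. Since $\|x+\tau x'\|_K=1+\frac12g\tau^2+O(\tau^3)$, the two roots are $\tau(\pm\sqrt\eps)$, for a smooth function $\tau(r)=\sqrt{2/g}\,r+O(r^2)$. The Hilbert norm of the vector $\rho x'$ at the point $\rho x$ is therefore
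\[
\frac12\Bigl(\frac1{\tau(\sqrt\eps)}-\frac1{\tau(-\sqrt\eps)}\Bigr)=\sqrt{\frac g{2\eps}}+O(\sqrt\eps).\qedhere
\]
\end{proof}

Together with Theorem \ref{main:regularized}, this gives the first equality in \eqref{eq:main}, and
\begin{equation}\label{eq:W}
W_\eps(G)=\frac{2\pi\Omega}{\sqrt{2\eps}}+2\pi\V(K)+o(1).
\end{equation}
For the unit disc, $|K^z|=\pi(1-|z|^2)^{-3/2}$ and $\vol_K(\rho K)=2\pi\bigl((1-\rho^2)^{-1/2}-1\bigr)$. Hence $\V=-2\pi$ for ellipses.

\begin{Remark}
Accordingly, $B_K(-3)=-2\pi^2$ for an ellipse. The example in \cite[Section 9]{Fai} gives $+2\pi^2$. The boundary integral used there has the opposite sign to $B_K$, as one sees at $z=0$.
\end{Remark}

\begin{Lemma}\label{lem:liouville}
Let $G$ be admissible, and $v$ a smooth function on the torus. Then for some constant $c$,
\[
W_\eps(e^vG)-W_\eps(G)=\frac c{\sqrt\eps}+\iint\bigl(2v_{st}\log G-v_sv_t\bigr)\,ds\,dt+o(1).
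\]
The integral vanishes if $v=\alpha(s)+\beta(t)$.
\end{Lemma}
\begin{proof}
For $0\leq\lambda\leq1$, put $H=e^{\lambda v}G$ and $\ell=\log(H+\eps)$. Integrating by parts,
\[
\frac d{d\lambda}W_\eps(H)=2\iint\frac{vH}{H+\eps}\,\ell_{st}
=2\iint v_{st}\,\ell-2\iint v\Bigl(\frac{\eps H_{st}}{(H+\eps)^2}-\frac{\eps H_sH_t}{(H+\eps)^3}\Bigr).
\]
Consider the last integral. Away from the diagonal its integrand is $O(\eps)$. Near the diagonal we write $H=\tau^2$, so that $H_sH_t=4\tau^2\tau_s\tau_t$, and use $(s,\tau)$ as coordinates. That part of the integral takes the form
\[
\int_{-\tau_0}^{\tau_0}\Bigl(\frac{\eps\,a(\tau)}{(\tau^2+\eps)^2}+\frac{\eps\tau^2\,b(\tau)}{(\tau^2+\eps)^3}\Bigr)d\tau
\]
with $a,b$ smooth. The values $a(0),b(0)$ contribute $c_\lambda\eps^{-1/2}+O(\eps)$. The linear terms of $a$ and $b$ contribute nothing by parity, and the remainders contribute $O(\sqrt\eps)$. All estimates are uniform in $\lambda$.

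On the other hand, $\ell\to\lambda v+\log G$ in $L^1$, uniformly in $\lambda$. It remains to integrate in $\lambda$, and note that $\iint vv_{st}=-\iint v_sv_t$. The last assertion is clear.
\end{proof}

\subsection{Sending a point to infinity}
Fix $o\in\partial K$, and represent $K$ as the epigraph of $\varphi$. From now on the parameter on $\partial K$ is the abscissa $t\in\R\cup\{\infty\}=\R\PP^1$.

This parameter is smooth at $o$. Indeed, in the affine coordinates $(w_1,w_2)=(t/y,1/y)$ near $o$, the boundary is given by $w_2=w_1^2k(w_1)$, with $k$ smooth and positive. So $1/t=w_1k(w_1)$ is a local coordinate, and $\varphi(t)/t^2=k(w_1)$. It follows that
\[
X(t)=\frac{(1,t,\varphi(t))}{1+t^2},\qquad
\Xi(s)=(1+s^2)\,X(s)\times X'(s)=\frac{(s\varphi'(s)-\varphi(s),-\varphi'(s),1)}{1+s^2}
\]
are smooth, nowhere vanishing lifts to $\R^3$ of the curve and of its dual, defined on all of $\R\PP^1$. Any two lifts differ by a smooth factor, and so
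\[
G=e^{\alpha(s)+\beta(t)}\langle\Xi(s),X(t)\rangle=e^{\alpha(s)+\beta(t)}\,e^{u}\,G_0,\qquad G_0=\frac{(t-s)^2}{2(1+s^2)(1+t^2)} .
\]
As $G$ and $G_0$ are both admissible, $u$ is smooth on the torus $\R\PP^1\times\R\PP^1$. The case $u=0$ is that of the conic $\varphi=t^2/2$. By \eqref{eq:W} and Lemma \ref{lem:liouville},
\begin{equation}\label{eq:action}
2\pi\bigl(\V(K)+2\pi\bigr)=4J-\iint u_su_t\,ds\,dt,\qquad J:=\frac12\iint u_{st}\log G_0\,ds\,dt .
\end{equation}

Below, $\pv\iint$ denotes the limit of the integral over $\{|s|,|t|\leq L,\ |t-s|\geq\eta\}$, as first $\eta\to0$ and then $L\to\infty$.

\begin{Lemma}\label{lem:parts}
It holds that $\displaystyle\pv\iint\frac{u_t}{t-s}\,ds\,dt=J=-\pv\iint\frac{u_s}{t-s}\,ds\,dt$.
\end{Lemma}
\begin{proof}
We have $-\frac12\partial_s\log G_0=\frac1{t-s}+\frac s{1+s^2}$. Integrating by parts in $s$ on the square $Q=[-L,L]^2$,
\[
\frac12\iint_Qu_{st}\log G_0=\frac12\int_{-L}^L\bigl[u_t\log G_0\bigr]_{s=-L}^{s=L}dt+\iint_Q\frac{u_t}{t-s}+\iint_Q\frac{s\,u_t}{1+s^2},
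\]
with a principal value at the diagonal. The points $\pm L$ have the same limit in $\R\PP^1$, and $s\mapsto\log G_0(s,\cdot)$ is continuous from $\R\PP^1$ to $L^1(\R\PP^1)$. So the first term on the right tends to zero. The last term is $O(L^{-1}\log L)$, since $u(s,L)-u(s,-L)=O(L^{-1})$ uniformly in $s$. This proves the first equality. The second follows by exchanging the roles of $s$ and $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:inequality}]
By \eqref{eq:F}, $F_s=-(t-s)\varphi''(s)$, and so $(t-s)F_{st}=F_s$. In terms of $u$, this equation reads
\[
u_{st}+u_su_t=\frac{2u_t-u_s}{t-s}.
\]
Integrating it and using Lemma \ref{lem:parts}, we get $\iint u_su_t=3J$. Thus the right hand side of \eqref{eq:action} equals $J$. By Lemma \ref{lem:parts} and \eqref{eq:ut},
\[
J=\pv\iint\frac{q-1}{(t-s)^2}\,ds\,dt .
\]
The domains defining the principal value are symmetric in $s$ and $t$, and $q(t,s)=1/q(s,t)$. Pairing $(s,t)$ with $(t,s)$ gives $J=\E_o(K)$. This proves \eqref{eq:main}. The equality case is Lemma \ref{lem:equality}.
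\end{proof}

\section{Bodies of finite regularized volume}\label{sec:WP}

We first show that $\E$ controls the quasisymmetry constant of $\varphi'$.

\begin{Lemma}\label{lem:doubling}
Let $\varphi$ be regular with $\E(\varphi)<\infty$, and put $k=e^{12+6\E(\varphi)}$. Then $\mu(I')\leq k\mu(I)$ for any two adjacent intervals $I,I'$ of equal length. Moreover, $q\leq2(1+k)$.
\end{Lemma}
\begin{proof}
We may assume $I=[-1,0]$ and $I'=[0,1]$. For $-1\leq s\leq-\frac12$, we have $F(s,2)\geq\mu(I')$ and $F(s,0)\leq\mu(I)$ by \eqref{eq:moments}. Hence by \eqref{eq:ut},
\[
\frac12\log\frac{\mu(I')}{\mu(I)}\leq\int_{-1}^{-1/2}\!\!\int_0^2\frac{1+q}{t-s}\,dt\,ds\leq6+3\E(\varphi).
\]
In the last step we used $1+q\leq3+(q+q^{-1}-2)$ and $\frac12\leq t-s\leq3$. Applying the result to the two halves of $[s,t]$, we see that both integrals in \eqref{eq:moments} lie between $\frac1{2(1+k)}(t-s)\mu[s,t]$ and $(t-s)\mu[s,t]$.
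\end{proof}

\begin{Proposition}\label{prop:lower}
If $\overline\V(K)<\infty$, then $K$ is regular, and $-2\pi+\frac1{2\pi}\E_o(K)\leq\overline\V(K)$ for every $o\in\partial K$.
\end{Proposition}
\begin{proof}
Take smooth $K_j\to K$ with $\V(K_j)\to\overline\V(K)$. The ellipse of maximal area in $K$ touches $\partial K$ in at least three points $p_1,p_2,p_3$, and $K$ has a unique supporting line at each of them. Let $p_4$ be the intersection of the lines at $p_1$ and $p_2$. The four points are in general position, so there is a projective map $\gamma$ taking them to $[0:0:1]$, $[1:0:0]$, $[1:1:1]$, $[0:1:0]$, respectively.

Choose points of $\partial K_j$ converging to $p_1,p_2,p_3$. Their tangent lines converge as well, and the same construction gives projective maps $\gamma_j\to\gamma$. Then $\gamma_jK_j$ is the epigraph of a function with $\varphi_j(0)=\varphi_j'(0)=0$ and $\varphi_j(1)=1$.

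By Theorem \ref{main:inequality}, the sequence $\E(\varphi_j)$ is bounded. By Lemma \ref{lem:doubling}, the maps $\varphi_j'$ are uniformly quasisymmetric, and $\varphi'_j(1)=1+q_j(0,1)$ is bounded away from $0$ and $\infty$. Such a family is compact \cite{BA}: a subsequence converges locally uniformly to a homeomorphism of $\R$. Thus $\gamma K$ is the epigraph of a regular function, and $K$ is regular.

Now let $o\in\partial K$ be arbitrary. Choose $o_j\in\partial K_j$ tending to $o$, and converging charts at these points. The corresponding functions $q_j$ converge pointwise to $q$. By Fatou's lemma $\E_o(K)\leq\liminf\E_{o_j}(K_j)$, and Theorem \ref{main:inequality} completes the proof.
\end{proof}

\begin{Proposition}\label{prop:WP}
If $\varphi$ is regular and $\E(\varphi)<\infty$, then $\varphi'$ is of Weil--Petersson class.
\end{Proposition}
\begin{proof}
We have $(q-1)^2=q(q+q^{-1}-2)$, and $q$ is bounded by Lemma \ref{lem:doubling}. Hence $u_t\in L^2(\R^2)$ by \eqref{eq:ut}. So for almost every $s$, the function $u(s,\cdot)$ has finite one-sided limits at $s$. By Lebesgue's differentiation theorem, for almost every $s$ both limits equal $\sigma(s)$, where $e^\sigma$ is the density of the absolutely continuous part of $\mu$. Hardy's inequality in the variable $t$ gives
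\begin{equation}\label{eq:hardy}
\iint_{\R^2}\frac{|u(s,t)-\sigma(s)|^2}{(t-s)^2}\,ds\,dt\leq4\iint_{\R^2}u_t^2\,ds\,dt<\infty .
\end{equation}
By \eqref{eq:ut},
\[
\sigma(t)-\sigma(s)=\bigl(\sigma(t)-u(t,s)\bigr)+\log q+\bigl(u(s,t)-\sigma(s)\bigr).
\]
As $\log^2q\leq q+q^{-1}-2$, we conclude that $\|\sigma\|<\infty$.

It remains to show that $\mu$ has no singular part. Let $I=[a,a+r]$ and $I'=[a+2r,a+3r]$. Below, $C$ denotes constants independent of $I$. On $I\times I'$ we have $F\geq\frac r2\mu[a+r,a+\frac32r]$, and so $u\geq\log(\mu(I)/r)-C$ by Lemma \ref{lem:doubling}. By \eqref{eq:hardy}, the mean of $|u(s,t)-\sigma(s)|$ on $I\times I'$ is at most $C$. Therefore $\log(\mu(I)/r)\leq\sigma_I+C$. Jensen's inequality now gives $\mu(I)\leq C\int_Ie^\sigma$ for every $I$, so $\mu$ is absolutely continuous.
\end{proof}

\begin{Proposition}\label{prop:upper}
Let $K$ be regular, and assume that $\varphi'$ is of Weil--Petersson class for a point $o\in\partial K$. Then $\overline\V(K)\leq-2\pi+\frac1{2\pi}\E_o(K)<\infty$.
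\end{Proposition}
\begin{proof}
Put $\sigma=\log\varphi''$, and choose $\sigma_j\in C_c^\infty(\R)$ with $\|\sigma_j-\sigma\|\to0$. We may arrange that the two moments $m_i=\int x^i(e^{\sigma_j}-1)dx$, $i=0,1$, vanish. Indeed, fix $\chi_0,\chi_1\in C_c^\infty(1,2)$ with $\int x^i\chi_l=\delta_{il}$, and subtract
\[
m_0L^{-1}\chi_0(x/L)+m_1L^{-2}\chi_1(x/L)
\]
from $e^{\sigma_j}$. For fixed $j$ and large $L$, this changes $\sigma_j$ by a function of seminorm $O(L^{-1})$.

Next add a constant to $\sigma_j$, so that its mean on $[0,1]$ is that of $\sigma$. Define $\varphi_j$ by $\varphi_j''=e^{\sigma_j}$, $\varphi_j(0)=\varphi(0)$ and $\varphi_j'(0)=\varphi'(0)$. By the moment conditions, $\varphi_j$ agrees with a single quadratic polynomial outside a compact set. So the boundary of the corresponding body $K_j$ is a conic near $o$, and $K_j$ is smooth.

We have $\sigma_j\to\sigma$ in $L^2_{loc}$, and by \eqref{eq:trudinger}, $e^{\sigma_j}\to e^\sigma$ in $L^1_{loc}$. Hence $K_j\to K$, and $q_j\to q$ pointwise. We claim that
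\begin{equation}\label{eq:domination}
q_j+q_j^{-1}-2\leq C\osc(\sigma_j,[s,t])^2,
\end{equation}
with $C$ independent of $j,s,t$. To check this, we may assume that $[s,t]=[0,1]$ and that $\sigma_j$ has mean zero there. By Jensen's inequality and \eqref{eq:trudinger}, both integrals in \eqref{eq:moments} are bounded below by a positive constant. Their difference has absolute value
\[
\Bigl|\int_0^1(1-2x)(e^{\sigma_j}-1)\,dx\Bigr|\leq\int_0^1|\sigma_j|e^{|\sigma_j|}dx\leq C\osc(\sigma_j,[0,1]),
\]
by the Cauchy--Schwarz inequality and \eqref{eq:trudinger}. This proves \eqref{eq:domination}.

By \eqref{eq:osc} applied to $\sigma_j-\sigma$, the right hand side of \eqref{eq:domination} converges in $L^1$ with respect to $(t-s)^{-2}ds\,dt$. The generalized dominated convergence theorem gives $\E(\varphi_j)\to\E(\varphi)<\infty$. It remains to apply Theorem \ref{main:inequality} to $K_j$.
\end{proof}

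\begin{proof}[Proof of Theorem \ref{main:WP}]
By Proposition \ref{prop:lower}, (1) implies (2) for every $o$. By Proposition \ref{prop:WP}, (2) implies (3) for the same $o$. By Proposition \ref{prop:upper}, (3) implies (1). The formula for $\overline\V$ follows from Propositions \ref{prop:lower} and \ref{prop:upper}, and the minimizers are given by Lemma \ref{lem:equality}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyperbolic}]
We use the following theorem of Benoist \cite{Ben}. If a family of convex bodies in $\R\PP^n$ is projectively invariant, is closed in the space of convex bodies, and consists of strictly convex bodies, then their Hilbert metrics are Gromov hyperbolic with a common constant. The family $\{\overline\V\leq M\}$ is closed by the definition of $\overline\V$, and invariant by Theorem \ref{main:regularized}. Its members are strictly convex by Theorem \ref{main:WP}.
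\end{proof}

\section{Dimension three}\label{sec:three}

Let $K\subset\R^3$ be smooth with $0\in\inter(K)$. Let $\nu$ and $\nu^o$ be the cone measures of $\partial K$ and $\partial K^o$, of total mass $3|K|$ and $3|K^o|$. The product $\nu\times\nu^o$ is invariant under linear maps.

Given $p\in\partial K$, choose linear coordinates in which $p=e_3$, and $\partial K$ is locally the graph $x_3=1-f(y)$ with $f(y)=\frac12|y|^2+O(|y|^3)$. Put
\[
w=1-f+\langle y,\nabla f\rangle=1+\tfrac12|y|^2+O(|y|^3).
\]
The normal map to $\partial K^o$ is $y\mapsto(\nabla f,1)/w$. Identifying the two boundaries through it,
\[
d\nu=w\,dy,\qquad d\nu^o=w^{-3}\det\nabla^2f\,dy .
\]
The centro-affine metric is $w^{-1}\nabla^2f$, and its area element is $dA=\sqrt{d\nu\,d\nu^o}$. At the point $p$, set $C_{ijk}=f_{ijk}(0)$ and $T_k=C_{iik}$, summing over repeated indices. The Fubini--Pick form $C_0$ is the trace-free part of $C$, so that $|C_0|^2=|C|^2-\frac34|T|^2$. By the theorem of Maschke, Pick and Berwald, it vanishes identically if and only if $\partial K$ is a quadric, see \cite{NS}.

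\begin{Lemma}\label{lem:coefficients}
The push-forward of $\nu\times\nu^o$ under $G(x,\xi)=1-\langle x,\xi\rangle$ has density $a_0+a_1r+O(r^2)$ near $r=0$, where
\[
a_0=2\pi\Omega(K),\qquad a_1-a_0=2\pi\Bigl(-4\pi+\frac1{12}\int|C_0|^2dA\Bigr).
\]
\end{Lemma}
\begin{proof}
The density is smooth on an interval $[0,r_0]$ by the Morse lemma, as in section \ref{sec:regularized}. Hence $\iint e^{-\lambda G}d\nu\,d\nu^o=a_0\lambda^{-1}+a_1\lambda^{-2}+O(\lambda^{-3})$ as $\lambda\to\infty$.

Let $\xi$ be the normal at $p$. In the coordinates above $G=f$, and $d\nu^o=dA$ at $p$. Laplace's method gives
\[
\int e^{-\lambda f}w\,dy=\frac{2\pi}\lambda+\frac{2\pi}{\lambda^2}\Bigl(1+\frac1{12}|C|^2+\frac18|T|^2-\frac18f_{iijj}\Bigr)+O(\lambda^{-3}).
\]
The function $\psi=\log(d\nu^o/d\nu)=\log\det\nabla^2f-4\log w$ is defined on all of $\partial K$, and changes by a constant under linear maps. At $p$, the Christoffel symbols of the centro-affine metric are $\frac12C_{ijk}$, and $\nabla\psi=T$. Thus
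\[
\Delta\psi=f_{iijj}-|C|^2-8-\tfrac12|T|^2 .
\]
Since $\int\Delta\psi\,dA=0$, we obtain $a_0=2\pi\Omega(K)$ and
\[
a_1=2\pi\int\Bigl(\frac1{16}|T|^2-\frac1{24}|C|^2\Bigr)dA .
\]

The Hessian metric $\nabla^2f$ has curvature $\frac14(C_{12k}C_{12k}-C_{11k}C_{22k})=\frac18(|C|^2-|T|^2)$ at $p$. The conformal factor $w^{-1}$ adds $\frac12\Delta\log w=1$ to it. By the Gauss--Bonnet theorem,
\[
\Omega(K)=4\pi-\frac18\int(|C|^2-|T|^2)\,dA .
\]
Subtracting $a_0$ from $a_1$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:three}]
Write $\rho=e^{-\tau}$, so that $\eps=e^\tau-1$, and put $V(\tau)=\omega_3\vol_K(\rho K)$. By \eqref{eq:polar},
\[
V(\tau)=\iint d\nu(x)\,d\nu^o(\xi)\int_0^\rho\!\!\int_0^1\frac{(ab)^3}{(1-ab\langle x,\xi\rangle)^4}\,\frac{db}b\,\frac{da}a .
\]
Differentiating twice and applying Lemma \ref{lem:coefficients},
\[
V''(\tau)=e^\tau\iint\frac{d\nu\,d\nu^o}{(G+\eps)^4}
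=e^\tau\Bigl(\frac{a_0}{3\eps^3}+\frac{a_1}{6\eps^2}+O(\eps^{-1})\Bigr)
=\frac{a_0}{3\tau^3}+\frac{a_1-a_0}{6\tau^2}+O(\tau^{-1}).
\]
Hence $V(\tau)=\frac{a_0}{6\tau}-\frac{a_1-a_0}6\log\tau+O(1)$ as $\tau\to0$. As $1/\tau=e^R+O(1)$ and $\omega_3=4\pi/3$, this is the stated expansion. The coefficient of $R$ equals $-\pi$ exactly when $C_0=0$, that is, when $K$ is an ellipsoid.
\end{proof}

\end{document}
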